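\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Principal minors and the two-sided Slepian problem]
{Principal minors and the two-sided Slepian problem
with applications to stable processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the pairs of centered Gaussian vectors $X,Y$ in $\R^n$
for which
$\Prob(|X_i|\le h_i,\ i\le n)\ge \Prob(|Y_i|\le h_i,\ i\le n)$
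for all $h_1,\dots,h_n>0$. This happens if and only if every principal
minor of the covariance matrix of $X$ is at most the corresponding minor
for $Y$. More generally, for arbitrary $X$ and $Y$ we find the best
constant in this comparison, and we allow symmetric convex sets in place
of intervals. The Gaussian correlation inequality is the special case
given by Fischer's determinant inequality. The proof is elementary. It
rests on a mean value theorem: for a smooth even function $V$, the
quotient $\E e^{-V(X)}/\E e^{-V(Y)}$ does not change if $V$ is replaced
by a suitable quadratic form whose matrix lies in the closed convex hull
of the Hessians of $V$. As applications, we show that the volume of the
unit ball of a subspace of $\ell_r^n$, $0<r\le\infty$, is monotone in
the absolute values of the Pl\"ucker coordinates, and we prove
correlation inequalities for stable vectors whose dependence is weakened
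by an arbitrary correlation matrix.
\end{abstract}

\maketitle

\section{Introduction}

The comparison of Gaussian processes by means of their covariances goes
back to Slepian \cite{Sl}. Let $X$ and $Y$ be centered Gaussian vectors
in $\R^n$ with covariance matrices $A=(a_{ij})$ and $B=(b_{ij})$.
Slepian's lemma says that, if the variances agree and $a_{ij}\ge b_{ij}$
for all $i,j$, then $X$ is at least as likely as $Y$ to stay below any
given barrier. To estimate norms and small ball probabilities one needs
the two-sided inequality
\begin{equation}\label{box}
\begin{gathered}
\Prob(|X_1|\le h_1,\dots,|X_n|\le h_n)\ge
\Prob(|Y_1|\le h_1,\dots,|Y_n|\le h_n)\\
\text{for all } h_1,\dots,h_n>0 .
\end{gathered}
\end{equation}
It has been known since the 1960s that Slepian's condition does not imply
\eqref{box}, even if all correlations are non-negative (see \cite{Si2}).
By the two-sided Slepian problem we mean the problem of deciding which
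pairs $A,B$ satisfy \eqref{box}.

Many sufficient conditions have been found. Anderson \cite{An} proved
\eqref{box} when $B-A$ is positive semidefinite, and Khatri \cite{Kh} and
\v Sid\'ak \cite{Si1} proved it when $B$ is the diagonal part of $A$.
Further cases were treated in \cite{Si2,DG,KR}. The case where $B$ is a
block diagonal part of $A$ is the Gaussian correlation problem (see
\cite{SSZ} for its history). Koldobsky \cite{Ko} studied this case, for
Gaussian and stable vectors, by means of positive definite distributions.
He obtained the integrated inequality
\begin{equation}\label{moment}
\E\big(\max_{i\le n}|X_i|\big)^{-p}\ge
\E\big(\max_{i\le n}|Y_i|\big)^{-p}
\end{equation}
for positive $p\in[n-3,n)$, and he showed that the positive definiteness
behind his method fails for smaller $p$.

The correlation problem was solved by Royen \cite{Ro1} (see also
\cite{LM}). His proof expresses the derivative of the probability of a
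box through the derivatives of the principal minors of the covariance
matrix. Thus it gives \eqref{box} whenever $A$ can be joined to $B$ by a
smooth path of covariance matrices along which no principal minor
decreases; other inequalities of this kind are in \cite{Ro2}. A second
proof is due to E.~Milman \cite{Mi}. It uses the theorem of Nakamura and
Tsuji \cite{NT1} that the constant in the inverse Brascamp--Lieb
inequality for even log-concave functions can be computed on Gaussian
functions (see \cite{NT2,MNT} for later developments). In our setting
that theorem covers the vectors $Y$ with independent blocks.

In this paper we solve the problem for all pairs $A,B$. Denote by $A_S$
the submatrix of $A$ with rows and columns in $S$. We prove that
\eqref{box} holds if and only if
\begin{equation}\label{minors}
\det A_S\le \det B_S\quad\text{for every }S\subset\{1,\dots,n\}.
\end{equation}
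No independence is assumed, and no path is needed. In every dimension
$n\ge3$ there are pairs which satisfy \eqref{minors} and cannot be joined
by a path with monotone minors.

In Section 2, we prove the mean value theorem on which everything else
depends. We use the invariance of a pair of independent copies of a
Gaussian vector under the rotation by $\pi/4$. This is an old device. It
appears in the work of Lieb \cite{Li} and Ball (see \cite{Ba}) on the
Brascamp--Lieb inequality, and in \cite{SSZ,NT1,Mi}, which are the closest
predecessors of our argument. The point here is that, for an even
function, the two rotated variables play symmetric roles. They can
therefore be changed from $X$ to $Y$ one at a time, with the other
variable fixed. Since we never pass to a marginal, the argument works for
every $Y$ and for every convex constraint on the Hessian.

In Section 3, we prove that \eqref{box} and \eqref{minors} are equivalent
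to each other and to the weighted forms of \eqref{moment}. We also find
the best constants when \eqref{minors} fails. For non-singular $A,B$ and
every symmetric box $Q$ with sides parallel to the axes,
\[
\min_S\Big(\frac{\det B_S}{\det A_S}\Big)^{1/2}\le
\frac{\Prob(X\in Q)}{\Prob(Y\in Q)}\le
\max_S\Big(\frac{\det B_S}{\det A_S}\Big)^{1/2}.
\]
We then settle the case of equality for non-singular $A$, pass to products
of symmetric convex sets, and give applications to Markov sequences and
to volumes.

In Section 4, we show that multiplying the blocks of the covariance
matrix by the entries of any correlation matrix can only decrease the
measure of a product of symmetric convex sets. We extend this to symmetric
$q$-stable vectors and derive inequalities for the moments of their norms.
The comparison of a stable vector with the vector having independent
blocks is due to Eskenazis, Nayar and Tkocz \cite{ENT}. It appears here
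as the two ends of a longer chain of inequalities.

\section{A mean value theorem for quotients of Gaussian integrals}

All Gaussian vectors in this paper are centered, and they may be
degenerate. We write $(x,y)$ and $|x|$ for the scalar product and the
Euclidean norm, and $V''$ for the Hessian of a function $V$. In this
section and the next, $X$ and $Y$ are Gaussian vectors in $\R^n$ with
covariance matrices $A$ and $B$. If $T$ is a symmetric matrix and
$I+A^{1/2}TA^{1/2}$ is positive definite, then
\begin{equation}\label{gauss}
\E\, e^{-(TX,X)/2}=\det(I+A^{1/2}TA^{1/2})^{-1/2}=\det(I+AT)^{-1/2}.
\end{equation}

\begin{definition}
A non-empty compact convex set $\C$ of symmetric $n\times n$ matrices is
called admissible if $I+A^{1/2}TA^{1/2}$ and $I+B^{1/2}TB^{1/2}$ are
positive definite for every $T\in\C$. For $L\ge0$, we denote by
$\V(\C,L)$ the class of even functions $V\in C^2(\R^n)$ such that, for
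all $x,y\in\R^n$,
\[
V''(x)\in\C,\qquad \|V''(x)-V''(y)\|_{op}\le L|x-y|.
\]
\end{definition}

For example, every non-empty compact convex set of positive semidefinite
matrices is admissible.

Fix an admissible set $\C$, and let $V\in\V(\C,L)$. The gradient of $V$
vanishes at the origin, so by Taylor's formula
\begin{equation}\label{taylor}
V(x)-V(0)=\tfrac12(T_xx,x),\qquad T_x=\int_0^1 2(1-t)V''(tx)\,dt .
\end{equation}
Here $T_x\in\C$ and $\|T_x-V''(0)\|_{op}\le L|x|$. By the compactness of
$\C$, there is $\delta>0$, depending only on $\C,A,B$, such that
\begin{equation}\label{domin}
\exp\big(V(0)-V(A^{1/2}z)-|z|^2/2\big)\le e^{-\delta|z|^2},
\qquad z\in\R^n,
\end{equation}
and the same holds with $B$ in place of $A$. In particular, the quotient
\[
R(V)=\frac{\E\, e^{-V(X)}}{\E\, e^{-V(Y)}}
\]
is finite and positive. It does not change when a constant is added
to $V$.

For $a\in\R^n$, put
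\[
V_a(x)=V\Big(\frac{a+x}{\sqrt2}\Big)+V\Big(\frac{a-x}{\sqrt2}\Big).
\]
This operation brings $V$ closer to a quadratic form, whatever $a$ is.

\begin{lemma}\label{flat}
If $V\in\V(\C,L)$, then $V_a\in\V(\C,L/\sqrt2)$ for every $a\in\R^n$.
Moreover, $V_a(x)=V_x(a)$ for all $a,x\in\R^n$.
\end{lemma}

\begin{proof}
Clearly $V_a$ is even, and
\[
V_a''(x)=\frac12V''\Big(\frac{a+x}{\sqrt2}\Big)
+\frac12V''\Big(\frac{a-x}{\sqrt2}\Big).
\]
This matrix belongs to the convex set $\C$, and it is a Lipschitz function
of $x$ with constant $L/\sqrt2$. The last statement holds because $V$ is
even.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{swap}
If $V\in\V(\C,L)$, then $R(V)\ge\inf_{a\in\R^n}R(V_a)$.
\end{lemma}

\begin{proof}
Denote the infimum by $\mu$. Then $\mu\ge0$, and
\begin{equation}\label{eacha}
\E\, e^{-V_a(X)}\ge \mu\,\E\, e^{-V_a(Y)}\qquad\text{for every }a\in\R^n.
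\end{equation}
Let $X,X',Y,Y'$ be independent, where $X'$ is a copy of $X$ and $Y'$ is a
copy of $Y$. The vectors $(X'+X)/\sqrt2$ and $(X'-X)/\sqrt2$ are again
independent copies of $X$, and similarly for $Y$. Therefore
\[
\E\, e^{-V_{X'}(X)}=\big(\E\, e^{-V(X)}\big)^2,\qquad
\E\, e^{-V_{Y}(Y')}=\big(\E\, e^{-V(Y)}\big)^2 .
\]
We apply \eqref{eacha} conditionally on $X'$, then use the identity
$V_a(x)=V_x(a)$, and then apply \eqref{eacha} conditionally on $Y$:
\[
\E\, e^{-V_{X'}(X)}\ge \mu\,\E\, e^{-V_{X'}(Y)}
=\mu\,\E\, e^{-V_{Y}(X')}\ge \mu^2\,\E\, e^{-V_{Y}(Y')}.
\]
Hence $R(V)^2\ge \mu^2$.
\end{proof}

\begin{theorem}\label{mean}
Let $\C$ be admissible, $L\ge0$ and $V\in\V(\C,L)$. Then there exists
$T\in\C$ such that
\[
\frac{\E\, e^{-V(X)}}{\E\, e^{-V(Y)}}
=\Big(\frac{\det(I+BT)}{\det(I+AT)}\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Denote the right-hand side by $r(T)$. This is a continuous function
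on $\C$. Fix $\epsilon>0$ and put $W_0=V-V(0)$. If $W_j$ has been defined,
use Lemma~\ref{swap} to choose $a$ with
$R((W_j)_a)\le R(W_j)+2^{-j-1}\epsilon$, and put
$W_{j+1}=(W_j)_a-(W_j)_a(0)$. By Lemma~\ref{flat}, for every $j$,
\[
W_j\in\V(\C,2^{-j/2}L),\qquad W_j(0)=0,\qquad R(W_j)\le R(V)+\epsilon .
\]
Pass to a subsequence along which $W_j''(0)$ converges to some $T\in\C$.
By \eqref{taylor},
\[
\big|W_j(x)-\tfrac12(W_j''(0)x,x)\big|\le 2^{-j/2}L|x|^3,
\]
so along this subsequence $W_j(x)\to\frac12(Tx,x)$ for every $x$. The
bound \eqref{domin} holds for all $W_j$ with the same $\delta$. Hence
dominated convergence and \eqref{gauss} give $R(W_j)\to r(T)$, and
$r(T)\le R(V)+\epsilon$. Since $\epsilon$ is arbitrary,
$\min_\C r\le R(V)$.

Interchanging $X$ and $Y$, we get $R(V)\le\max_\C r$. The set $\C$ is
connected, so $r$ takes the value $R(V)$ on it.
\end{proof}

\begin{remark}
The function $V$ in Theorem~\ref{mean} need not be convex. Only its
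evenness and the convexity of the set $\C$ were used.
\end{remark}

\section{Comparison of Gaussian vectors by principal minors}

We agree that the determinant of the empty matrix is $1$. If $T$ is the
diagonal matrix with entries $t_1,\dots,t_n$, then
\begin{equation}\label{expand}
\det(I+AT)=\sum_{S\subset\{1,\dots,n\}}\det A_S\prod_{i\in S}t_i .
\end{equation}
For $h\in\R^n$, put
\[
F_X(h)=\Prob(|X_1|\le h_1,\dots,|X_n|\le h_n),
\]
which is zero if some $h_i$ is negative. We pass from sets to non-negative
functions by the formula
\begin{equation}\label{layers}
\prod_{j=1}^m f_j(x_j)=\int_{(0,\infty)^m}\ \prod_{j=1}^m
\mathbf 1_{\{f_j\ge s_j\}}(x_j)\ ds_1\dots ds_m .
\end{equation}

The following is our main result. The case $c=1$ solves the two-sided
Slepian problem.

\begin{theorem}\label{main}
Let $X,Y$ be centered Gaussian vectors in $\R^n$ with covariance matrices
$A,B$, and let $0<c\le1$. The following are equivalent:
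\begin{enumerate}
\item[(i)] $c^2\det A_S\le\det B_S$ for every $S\subset\{1,\dots,n\}$;
\item[(ii)] $F_X(h)\ge c\,F_Y(h)$ for every $h\in(0,\infty)^n$;
\item[(iii)] for all non-negative even continuous functions
$f_1,\dots,f_n$ which are non-increasing on $[0,\infty)$,
\[
\E\prod_{i=1}^n f_i(X_i)\ge c\,\E\prod_{i=1}^n f_i(Y_i);
\]
\item[(iv)] for every $p>0$ and every $h\in(0,\infty)^n$,
\[
\E\Big(\max_{i\le n}\frac{|X_i|}{h_i}\Big)^{-p}\ge
c\,\E\Big(\max_{i\le n}\frac{|Y_i|}{h_i}\Big)^{-p},
\]
where infinite values are allowed.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Define $v_i$ on $\R$ by $v_i(0)=v_i'(0)=0$ and
\[
v_i''(t)=\min\big(1,(|t|-h_i)_+\big).
\]
This function is even, vanishes on $[-h_i,h_i]$ and is positive outside
this interval. For $N>0$, let $\C$ be the set of diagonal matrices with
entries in $[0,N]$. The function $V(x)=N\sum_i v_i(x_i)$ belongs to
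$\V(\C,N)$. By (i) and \eqref{expand}, we have
$\det(I+BT)\ge c^2\det(I+AT)$ for every $T\in\C$. Theorem~\ref{mean} gives
$\E\, e^{-V(X)}\ge c\,\E\, e^{-V(Y)}$. As $N\to\infty$, the function
$e^{-V}$ decreases to the indicator of $\prod_i[-h_i,h_i]$, and (ii)
follows.

(ii)$\Rightarrow$(iii). By monotone limits, (ii) extends to
$h\in[0,\infty]^n$. Each set $\{f_i\ge s\}$ is a closed symmetric interval
or is empty, so it remains to use \eqref{layers}.

(iii)$\Rightarrow$(i). Take $f_i(x)=e^{-tx^2/2}$ for $i\in S$, and $f_i=1$
for $i\notin S$. By \eqref{gauss}, $c^2\det(I+tA_S)\le\det(I+tB_S)$.
Divide by $t^{|S|}$ and let $t\to\infty$.

(ii)$\Rightarrow$(iv). This follows from the formula
\begin{equation}\label{negmom}
\E\, Z^{-p}=p\int_0^\infty t^{-p-1}\,\Prob(Z\le t)\,dt,
\end{equation}
valid for every random variable $Z\ge0$.

(iv)$\Rightarrow$(i). The empty set satisfies (i) because $c\le1$. Let
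$|S|=k\ge1$. Take $h_i=1$ for $i\in S$ and let the other $h_i$ tend to
infinity. By monotone convergence,
\[
\E\big(\max_{i\in S}|X_i|\big)^{-p}\ge
c\,\E\big(\max_{i\in S}|Y_i|\big)^{-p}.
\]
As $t\to0$, the quantity $t^{-k}\Prob(\max_{i\in S}|X_i|\le t)$ tends to
$(2/\pi)^{k/2}(\det A_S)^{-1/2}$, where the limit is infinite if $A_S$ is
singular. By \eqref{negmom},
\[
\lim_{p\uparrow k}\ (k-p)\,\E\big(\max_{i\in S}|X_i|\big)^{-p}
=k\,(2/\pi)^{k/2}(\det A_S)^{-1/2}.
\]
The same holds for $Y$, and (i) follows.
\end{proof}

Applying Theorem~\ref{main} to the pairs $X,Y$ and $Y,X$, we get

\begin{corollary}
If $A$ and $B$ are non-singular, then
\[
\inf_h\frac{F_X(h)}{F_Y(h)}
=\min_S\Big(\frac{\det B_S}{\det A_S}\Big)^{1/2},\qquad
\sup_h\frac{F_X(h)}{F_Y(h)}
=\max_S\Big(\frac{\det B_S}{\det A_S}\Big)^{1/2},
\]
where $h$ runs over $(0,\infty)^n$ and $S$ runs over all subsets of
$\{1,\dots,n\}$, including the empty one.
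\end{corollary}

The argument of Lemma~\ref{swap} also determines the case of equality.

\begin{proposition}\label{equality}
Suppose that $A$ is non-singular and the conditions of Theorem~\ref{main}
hold. If $F_X(h)=c\,F_Y(h)$ for one vector $h\in(0,\infty)^n$, then $c=1$
and $\det A_S=\det B_S$ for every $S$. In that case $F_X=F_Y$.
\end{proposition}

\begin{proof}
Write $\bar a=(|a_1|,\dots,|a_n|)$. Both points $(a\pm x)/\sqrt2$ belong
to $\prod_i[-h_i,h_i]$ if and only if $|a_i|+|x_i|\le\sqrt2h_i$ for all
$i$. As in Lemma~\ref{swap}, condition (ii) gives
\begin{align*}
F_X(h)^2&=\E\, F_X(\sqrt2h-\bar X)\ge c\,\E\, F_Y(\sqrt2h-\bar X)\\
&=c\,\E\, F_X(\sqrt2h-\bar Y)\ge c^2\,\E\, F_Y(\sqrt2h-\bar Y)
=c^2F_Y(h)^2 .
\end{align*}
By assumption, both inequalities are equalities. Since $X$ has a positive
density, $F_X=cF_Y$ almost everywhere in $\prod_i(0,\sqrt2h_i)$. In
particular, equality holds at some $h'$ with $h_i'>\frac65h_i$ for all
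$i$. Repeating the argument, we see that $F_X=cF_Y$ almost everywhere in
$(0,\infty)^n$.

Now \eqref{layers} and \eqref{gauss} give $c^2\det(I+AT)=\det(I+BT)$ for
every diagonal $T$ with positive entries. Comparing the coefficients in
\eqref{expand}, we find that $c=1$ and that all principal minors agree.
The last statement follows from Theorem~\ref{main}.
\end{proof}

\begin{example}
Let $n\ge3$ and $0<\rho<1/(n-1)$. Let $X$ and $Y$ have unit variances, and
let all correlations be equal to $-\rho$ for $X$ and to $\rho$ for $Y$. If
$|S|=k+1$, then
\[
\det A_S=(1+\rho)^k(1-k\rho),\qquad \det B_S=(1-\rho)^k(1+k\rho).
\]
The function $\log\frac{1+t}{1-t}$ is strictly convex on $[0,1)$ and
vanishes at zero. Hence $\det A_S\le\det B_S$, with strict inequality for
$k\ge2$. Therefore $F_X(h)>F_Y(h)$ for every $h\in(0,\infty)^n$.

The minors of orders one and two are the same for $A$ and $B$. Along a
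continuous path from $A$ to $B$ with monotone principal minors, the
absolute values of all entries would have to stay constant. So no such
path exists. Changing the signs of some coordinates does not help, because
it preserves the product $a_{12}a_{23}a_{13}$.
\end{example}

If $Y$ is a Markov sequence, the criterion reduces to the minors of orders
one and two. In this case Slepian's lemma has an exact two-sided analogue,
with covariances replaced by their absolute values.

\begin{corollary}
Suppose that $Y_1,\dots,Y_n$ is a Markov sequence and $a_{ii}=b_{ii}>0$
for all $i$. Then \eqref{box} holds if and only if $|a_{ij}|\ge|b_{ij}|$
for all $i,j$.
\end{corollary}

\begin{proof}
The condition is necessary, since it is \eqref{minors} for $|S|=2$.
Suppose that it holds. Since $\Var(X_j\mid X_i)=a_{jj}-a_{ij}^2/a_{ii}$,
we have $\Var(X_j\mid X_i)\le\Var(Y_j\mid Y_i)$. For
$S=\{i_1<\dots<i_k\}$,
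\begin{align*}
\det A_S&=\Var(X_{i_1})\prod_{l=2}^k
\Var(X_{i_l}\mid X_{i_1},\dots,X_{i_{l-1}})\\
&\le\Var(X_{i_1})\prod_{l=2}^k\Var(X_{i_l}\mid X_{i_{l-1}})
\le\Var(Y_{i_1})\prod_{l=2}^k\Var(Y_{i_l}\mid Y_{i_{l-1}}).
\end{align*}
By the Markov property, the last expression equals $\det B_S$.
\end{proof}

Let us pass from intervals to convex sets. Split the coordinates into $m$
groups, so that $\R^n=H_1\oplus\dots\oplus H_m$ and $x=(x^1,\dots,x^m)$.
By a \emph{symmetric convex product} we mean a set
$K=K_1\times\dots\times K_m$, where each $K_j\subset H_j$ is non-empty,
closed, convex and symmetric about the origin. For a subspace
$E\subset\R^n$, let $A_E$ be the matrix of the restriction of the form
$(Ax,y)$ to $E$ in an orthonormal basis.

\begin{theorem}\label{convex}
Let $0<c\le1$. The inequality $\Prob(X\in K)\ge c\,\Prob(Y\in K)$ holds
for every symmetric convex product $K$ if and only if
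\[
c^2\det A_E\le\det B_E
\]
for every subspace $E=E_1\oplus\dots\oplus E_m$ with $E_j\subset H_j$.
\end{theorem}

\begin{proof}
Suppose that the determinants satisfy the condition. Each $K_j$ is the
intersection of the slabs $\{x\in H_j:|(u,x)|\le1\}$, where $u$ runs over
a countable dense subset of the polar of $K_j$. By continuity of measure,
we may assume that
\[
K=\{x\in\R^n:\ |(u_l,x)|\le1,\ l=1,\dots,N\},
\]
where each $u_l$ lies in one of the spaces $H_j$. Consider the Gaussian
vectors $((u_l,X))_{l\le N}$ and $((u_l,Y))_{l\le N}$. If the vectors
$u_l$, $l\in S$, are linearly dependent, then the principal minors indexed
by $S$ vanish for both. Otherwise these minors are $g\det A_E$ and
$g\det B_E$, where $g$ is the Gram determinant of the vectors $u_l$,
$l\in S$, and $E$ is their span. The space $E$ has the required form, so
Theorem~\ref{main} applies.

Conversely, given $E$, take orthonormal bases of $E_1,\dots,E_m$ and let
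$u_1,\dots,u_N$ be their union. The sets
$\{x:|(u_l,x)|\le h_l,\ l\le N\}$ are symmetric convex products. It
remains to use the implication (ii)$\Rightarrow$(i) of
Theorem~\ref{main}.
\end{proof}

Letting the variances tend to infinity, we get a comparison theorem for
volumes. If vectors $u_1,\dots,u_n$ span $\R^k$ and $0<r\le\infty$, put
\[
D_r(u)=\big\{x\in\R^k:\
\big\|\big((u_1,x),\dots,(u_n,x)\big)\big\|_{\ell_r^n}\le1\big\}.
\]
These are the unit balls of the $k$-dimensional subspaces of $\ell_r^n$.
For $r=\infty$ we get all symmetric convex polytopes.

\begin{corollary}
Suppose that each of the systems $u_1,\dots,u_n$ and $w_1,\dots,w_n$ spans
$\R^k$, and that
\[
|\det(u_{i_1},\dots,u_{i_k})|\le|\det(w_{i_1},\dots,w_{i_k})|
\quad\text{for all }i_1<\dots<i_k .
\]
Then $\vol_k D_r(u)\ge\vol_k D_r(w)$ for every $0<r\le\infty$.
\end{corollary}

\begin{proof}
Let $g_S(u)$ and $g_S(w)$ be the Gram determinants of the vectors with
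indices in $S$. If $g_S(u)>0$, then $S$ is contained in the index set of a
basis formed by the $u_i$, so $g_S(w)>0$ as well. Hence there is
$\epsilon\in(0,1)$ such that
\[
\epsilon^{2k}g_S(u)\le\epsilon^{2|S|}g_S(w)
\]
whenever $|S|<k$. The same inequality holds for $|S|=k$ by assumption, and
both sides vanish for $|S|>k$.

Let $G$ be a standard Gaussian vector in $\R^k$ and $s>0$. The vectors
with coordinates $X_i=s(u_i,G)$ and $Y_i=\epsilon s(w_i,G)$ satisfy
condition (i) of Theorem~\ref{main} with $c=\epsilon^k$. Let
$f(t)=e^{-|t|^r}$ if $r<\infty$, and let $f$ be the indicator of $[-1,1]$
if $r=\infty$. After a change of variables, (iii) or (ii) gives
\[
\int_{\R^k}\prod_{i=1}^n f((u_i,x))\,e^{-|x|^2/(2s^2)}\,dx\ge
\int_{\R^k}\prod_{i=1}^n f((w_i,x))\,e^{-|x|^2/(2\epsilon^2s^2)}\,dx .
\]
As $s\to\infty$, the two sides tend to $\Gamma(1+k/r)\vol_k D_r(u)$ and
$\Gamma(1+k/r)\vol_k D_r(w)$.
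\end{proof}

For $r\le2$ the function $e^{-|t|^r}$ is a mixture of Gaussian functions,
and the corollary also follows from the Cauchy--Binet formula. For $r>2$
this function is not even positive definite, and that argument is not
available.

\section{Correlation inequalities for Gaussian and stable vectors}

We keep the decomposition $\R^n=H_1\oplus\dots\oplus H_m$. A
\emph{correlation matrix} is a positive semidefinite $m\times m$ matrix
$\Lambda=(\lambda_{jl})$ with ones on the diagonal. If a matrix $A$
consists of blocks $A^{jl}$, $1\le j,l\le m$, we denote by
$\Lambda\circ A$ the matrix with blocks $\lambda_{jl}A^{jl}$.

We need a well-known block form of Oppenheim's inequality \cite{Op}. For
$\Lambda=I$ it is Fischer's inequality. We include the short proof.

\begin{lemma}\label{opp}
If $A$ is positive semidefinite and $\Lambda$ is a correlation matrix,
then $\Lambda\circ A$ is positive semidefinite and
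$\det(\Lambda\circ A)\ge\det A$.
\end{lemma}

\begin{proof}
Write $\lambda_{jl}=\sum_k w_{jk}w_{lk}$, and let $D_k$ act on the $j$-th
block as multiplication by $w_{jk}$. Then $\sum_kD_k^2=I$ and
$\Lambda\circ A=\sum_kD_kAD_k$, which proves the first statement. Let
$e_\alpha$ and $f_\beta$ be orthonormal bases of eigenvectors of
$\Lambda\circ A$ and $A$, with eigenvalues $\nu_\alpha$ and $\mu_\beta$.
Then
\[
\nu_\alpha=\sum_\beta p_{\alpha\beta}\,\mu_\beta,\qquad
p_{\alpha\beta}=\sum_k(D_ke_\alpha,f_\beta)^2 .
\]
All row sums and column sums of $(p_{\alpha\beta})$ are equal to $1$. By
the inequality between the arithmetic and geometric means,
\[
\prod_\alpha\nu_\alpha\ge\prod_{\alpha,\beta}\mu_\beta^{\,p_{\alpha\beta}}
=\prod_\beta\mu_\beta . \qedhere
\]
\end{proof}

\begin{theorem}\label{schur}
Let $\Lambda$ be a correlation matrix, and let $X$ and $X_\Lambda$ be
Gaussian vectors with covariance matrices $A$ and $\Lambda\circ A$. Then,
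for every symmetric convex product $K$,
\[
\Prob(X\in K)\ge\Prob(X_\Lambda\in K).
\]
\end{theorem}

\begin{proof}
Let $E=E_1\oplus\dots\oplus E_m$ with $E_j\subset H_j$. In an orthonormal
basis made up of bases of the spaces $E_j$, we have
$(\Lambda\circ A)_E=\Lambda\circ A_E$. The result follows from
Lemma~\ref{opp} and Theorem~\ref{convex}.
\end{proof}

For $\Lambda=I$ this is the Gaussian correlation inequality, and the case
$m=2$ is contained in Royen's proof \cite{Ro1}. For $m\ge3$ there need not
be a path from $A$ to $\Lambda\circ A$ with monotone principal minors. For
instance, let $m=n=3$, let all off-diagonal entries of $\Lambda$ be
$-1/2$, and let $a_{12}a_{23}a_{13}\ne0$. This product changes sign when
we pass to $\Lambda\circ A$, whereas no entry can vanish along a path with
monotone minors.

\medskip

We now turn to stable vectors. Let $0<q\le2$, and let $X$ be a symmetric
$q$-stable vector in $\R^n$. Its characteristic function has the form
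\[
\exp\Big(-\int_0^1|(\xi,s(t))|^q\,dt\Big),\qquad \xi\in\R^n,
\]
where $s=(s^1,\dots,s^m):[0,1]\to\R^n$ has coordinates in $L_q([0,1])$.
For a correlation matrix $\Lambda$, put
\begin{equation}\label{charf}
\phi_\Lambda(\xi)=\exp\Big(-\int_0^1\Big(\sum_{j,l=1}^m
\lambda_{jl}\,(\xi^j,s^j(t))\,(\xi^l,s^l(t))\Big)^{q/2}dt\Big).
\end{equation}
The next lemma is a form of the classical representation of symmetric
stable laws as mixtures of Gaussian laws.

\begin{lemma}\label{mixture}
There is a random positive semidefinite matrix $A$ such that, for every
correlation matrix $\Lambda$ and every $\xi\in\R^n$,
\[
\phi_\Lambda(\xi)=\E\, e^{-((\Lambda\circ A)\xi,\xi)/2}.
\]
\end{lemma}

\begin{proof}
For $q=2$, take the constant matrix $A=2\int_0^1s(t)s(t)^{\top}dt$. For
$q<2$, choose $\kappa>0$ so that
\[
\kappa\int_0^\infty(1-e^{-zu/2})\,z^{-1-q/2}\,dz=u^{q/2},\qquad u\ge0 .
\]
Let $\Pi$ be a Poisson process on $(0,\infty)\times[0,1]$ with intensity
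$\kappa z^{-1-q/2}\,dz\,dt$, and put
\begin{equation}\label{series}
A=\sum_{(z,t)\in\Pi}z\,s(t)s(t)^{\top}.
\end{equation}
The integral of $\min(1,z|s(t)|^2)$ with respect to the intensity is a
constant multiple of $\int_0^1|s(t)|^q\,dt$, which is finite. So the
series converges absolutely with probability one. The required identity is
the formula for the Laplace functional of $\Pi$.
\end{proof}

By Lemma~\ref{mixture}, $\phi_\Lambda$ is the characteristic function of a
random vector $X_\Lambda$ which, given $A$, is Gaussian with covariance
matrix $\Lambda\circ A$. It is seen from \eqref{charf} that $X_\Lambda$ is
symmetric $q$-stable, and that each block $X_\Lambda^j$ has the same
distribution as $X^j$. If all entries of $\Lambda$ are equal to $1$, then
$X_\Lambda$ is distributed as $X$. From now on, $Y$ stands for the vector
whose blocks are independent and are distributed as $X^1,\dots,X^m$.

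\begin{theorem}\label{stable}
Let $0<q\le2$, let $\Lambda$ and $M$ be correlation matrices, and let
$M\circ\Lambda$ be their entrywise product. For every symmetric convex
product $K$,
\[
\Prob(X\in K)\ge\Prob(X_\Lambda\in K)\ge
\Prob(X_{M\circ\Lambda}\in K)\ge\Prob(Y\in K).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{opp}, $M\circ\Lambda$ is a correlation matrix. Applying
Theorem~\ref{schur} three times, conditionally on $A$, we get
\[
\Prob(X\in K)\ge\Prob(X_\Lambda\in K)\ge
\Prob(X_{M\circ\Lambda}\in K)\ge\Prob(X_I\in K).
\]
For $q=2$ the vector $X_I$ is distributed as $Y$, and the proof is
complete.

For $q<2$ we finish by a monotonicity argument, as in \cite{ENT}. Let
$g_j$ be the measure of $K_j$ for the Gaussian law with covariance matrix
$A^{jj}$. We regard $g_j$ as a function of the configuration $\Pi$, and
put $g_j=0$ if the series \eqref{series} does not converge absolutely. The
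blocks of $X_I$ are conditionally independent, so
\[
\Prob(X_I\in K)=\E\prod_{j=1}^m g_j,\qquad
\Prob(Y\in K)=\prod_{j=1}^m\E\, g_j .
\]
Adding a point to $\Pi$ adds a positive semidefinite matrix to $A^{jj}$.
By Theorem~\ref{convex} with one block (this case is Anderson's
inequality), $g_j$ does not increase. The Harris inequality for Poisson
processes \cite[Theorem 20.4]{LP} states that $\E(FG)\ge\E F\,\E G$ for
bounded measurable functions $F,G$ of $\Pi$ which do not increase when a
point is added. Applying it $m-1$ times, we get
$\Prob(X_I\in K)\ge\Prob(Y\in K)$.
\end{proof}

\begin{corollary}\label{norms}
Let $\|\cdot\|_j$ be arbitrary norms on the spaces $H_j$, let
$0<r\le\infty$, and put
\[
\|x\|=\big\|\big(\|x^1\|_1,\dots,\|x^m\|_m\big)\big\|_{\ell_r^m}.
\]
For every correlation matrix $\Lambda$,
\begin{align*}
&\E\|X\|^{-p}\ge\E\|X_\Lambda\|^{-p}\ge\E\|Y\|^{-p}
&&\text{if } p>0,\\
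&\E\|X\|^{p}\le\E\|X_\Lambda\|^{p}\le\E\|Y\|^{p}
&&\text{if } 0<p<r,
\end{align*}
where infinite values are allowed.
\end{corollary}

\begin{proof}
If $r=\infty$, the balls $\{\|x\|\le t\}$ are symmetric convex products,
so Theorem~\ref{stable} compares the distribution functions of the three
norms. If $r<\infty$, Theorem~\ref{stable} and \eqref{layers} give
\[
\E\, e^{-t\|X\|^r}\ge\E\, e^{-t\|X_\Lambda\|^r}\ge\E\, e^{-t\|Y\|^r},
\qquad t>0 .
\]
It remains to note that, up to positive constant factors, $\|x\|^{-p}$ and
$\|x\|^p$ are equal to
\[
\int_0^\infty t^{p/r-1}e^{-t\|x\|^r}\,dt\qquad\text{and}\qquad
\int_0^\infty t^{-p/r-1}\big(1-e^{-t\|x\|^r}\big)\,dt,
\]
respectively, the latter for $0<p<r$.
\end{proof}

\begin{remark}
The inequalities between $X$ and $Y$ in Corollary~\ref{norms} contain the
inequalities for the spaces $\ell_r^n$ proved in \cite{Ko}, and they also
follow from \cite{Ro1,ENT}. What is added here is the comparison with
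$X_\Lambda$ for an arbitrary $\Lambda$. For $q<2$ we have obtained only
sufficient conditions, and we do not know a criterion for \eqref{box}
which covers all pairs of symmetric $q$-stable vectors.
\end{remark}

\end{document}
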